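# Injectivity radius, positive pinching, and second cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an effective injectivity radius estimate for simply connected positively pinched manifolds, in all dimensions and for all pinching constants. If $0<\delta\le K\le 1$ and $\delta\le 1/2$, the injectivity radius and the volume are at least $\delta^{C}/N$. Here $C$ depends only on the dimension, and $N$ is the number of integral classes in $H^2$ of comass at most one. The dependence on $N$ is sharp, and a power of $\delta$ is unavoidable. For finite $\pi_2$ one has $N=1$, so the non-effective bounds of Fang–Rong and Petrunin–Tuschmann can be taken polynomial. For $K\le1$ and $\operatorname{Ric}\ge\delta$ we obtain a singly exponential bound.

## 0. Introduction

Let $M$ be a closed simply connected Riemannian manifold of dimension $m\ge3$. The group $H^2(M;\mathbb Z)$ is then a lattice in $H^2(M;\mathbb R)$.

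**Definition.** *Let $N(M)$ be the number of classes in $H^2(M;\mathbb Z)$ that are represented by a closed $2$-form $\omega$ with $|\omega(u,v)|\le1$ for all orthonormal $u,v$.*

This is a positive integer, and it equals $1$ if $\pi_2(M)$ is finite.

**Definition.** *The manifold $M$ is called $\delta$-pinched if its sectional curvature satisfies $0<\delta\le K\le1$.*

Estimating the injectivity radius of such a manifold is a classical problem. It is at least $\pi$ if $m$ is even ([K1]) or if $\delta\ge1/4$ ([K2], [CG], [KS1]). The same holds for $\delta\ge 1/4-\varepsilon$ with a very small $\varepsilon$ ([AM]). For $m=3$, Burago and Toponogov ([BT]) found an explicit bound for every $\delta$.

In higher odd dimensions no bound in terms of $m$ and $\delta$ can hold in general, because of the Aloff–Wallach spaces ([AW], [Hu]). Klingenberg and Sakai ([KS2]) and Yau ([Y]) asked for a bound that also depends on the topology of $M$. This has just been refuted on $S^2\times S^3$ ([ACH], [GJQT]).

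On the positive side, Fang and Rong ([FR1]) and Petrunin and Tuschmann ([PT]) proved that some bound $i_0(m,\delta)>0$ exists if $\pi_2(M)$ is finite. Further results of this kind are in [PRT] and [FR2]. These proofs pass to a limit of hypothetical counterexamples and give no value for $i_0$.

Two questions remain. How does $i_0$ depend on $\delta$? And what controls the injectivity radius when $\pi_2$ is infinite, given that topology does not? The following theorem answers the first up to the value of an exponent, and it answers the second.

**Theorem A.** *For each $m\ge3$ there is a constant $C$ with the following property. Let $M$ be a closed simply connected $m$-manifold with $0\le K\le1$ and $\operatorname{Ric}\ge\delta$, where $0<\delta\le1/2$; for example, let $M$ be $\delta$-pinched. Then*
$$\operatorname{inj}M\ge\frac{\delta^{C}}{N(M)}\qquad\text{and}\qquad\operatorname{vol}M\ge\frac{\delta^{C}}{N(M)}.$$
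*In particular, if $\pi_2(M)$ is finite, then $\operatorname{inj}M\ge\delta^C$.*

As far as we know, this is the first effective estimate for arbitrary $\delta$ in any odd dimension $m\ge5$. Berger spheres show that a power of $\delta$ must appear. Aloff–Wallach spaces show that the factor $1/N(M)$ has the right order (see section 3). We do not determine the best exponent $C$.

An integral class of comass at most one takes at most $1+2a$ different values on an integral cycle of area $a$. This gives a corrected form of the Klingenberg–Sakai conjecture.

**Corollary 1.** *Let $M$ be as in Theorem A. If $H_2(M;\mathbb Q)$ is spanned by integral cycles of areas $a_1,\dots,a_b$, then*
$$\operatorname{inj}M\ge\frac{\delta^C}{(1+2a_1)\cdots(1+2a_b)}.$$

For metrics bounded above by a fixed Riemannian metric, this is an effective version of the bounded Klingenberg–Sakai theorem of [PRT].

The results of [BT] and [PT] need only a lower bound on Ricci curvature, and our method also covers this case.

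**Theorem B.** *Let $M$ be a closed simply connected $m$-manifold, $m\ge3$, with $K\le1$ and $\operatorname{Ric}\ge\delta$, where $0<\delta\le1/2$. Then both $\operatorname{inj}M$ and $\operatorname{vol}M$ are at least*
$$\frac{\exp\big(-C\delta^{-(m+1)/2}\big)}{N(M)},$$
*where $C$ depends only on $m$.*

The proof also controls the part of homology that Gromov's Betti number theorem leaves unbounded.

**Corollary 2.** *If $M$ is as in Theorem A, then the torsion subgroup of $H_*(M;\mathbb Z)$ has order at most $(N(M)/\delta)^{C}$, with $C=C(m)$.*

For instance, the $7$-manifolds $P_k$ of [GWZ] are $2$-connected with $\pi_3(P_k)=\mathbb Z_k$, and positively curved metrics on them have recently been announced ([PQ]). By Corollary 2, the pinching constants of any such metrics tend to zero at least as fast as a negative power of $k$.

The proof of the theorems runs as follows.

We work on the frame bundle. By Myers' theorem, every sufficiently short loop there can be slid over the whole manifold, and the short loops generate an abelian group $\Gamma$. If the volume is small, there are many short loops, and hence many characters of $\Gamma$ that differ on them.

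A character need not be the holonomy of a connection with small curvature. We show that the obstruction lies in a torus of controlled dimension, so the box principle makes it small for a definite proportion of the characters. Each of these characters gives a class counted by $N(M)$. By Bochner's formula, two characters that give the same class almost agree on very short loops. Comparing the two counts proves the estimate.

The idea of playing second cohomology against positive Ricci curvature is due to [PT], where it is applied to a limit object. Here it is replaced by a finite count. The bound on the obstruction is a chain-level version, with control of norms, of Gromov's argument in [G]; compare also [W]. In it we use gradient flows of semiconcave functions in place of isotopies, as in Sharafutdinov's retraction and in [KPT]. Passing to the frame bundle goes back to Fukaya ([F]), and smoothing pinched metrics by Ricci flow goes back to Rong ([R]).

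Section 1 collects the tools, section 2 contains the proofs, and section 3 discusses sharpness and open questions.

## 1. Preliminaries

Positive constants depending only on the dimension are denoted by $C$ and $c$, and they may change from line to line. We write $|xy|$ for distance, $B(x,r)$ for closed balls, and $\mathbb T=\mathbb R/\mathbb Z$. For $z\in\mathbb T$, $|z|$ is the distance to $0$.

To treat both theorems at once, assume that $M$ is closed and simply connected with
$$-\kappa^2\le K\le1,\qquad \operatorname{Ric}\ge\delta,\qquad 0\le\kappa\le\sqrt m,\qquad 0<\delta\le\tfrac12 .$$
Put
$$\lambda=1+\kappa/\sqrt\delta,\qquad \Theta=e^\lambda/\delta .$$
Since $\Theta>2$, constant factors can be absorbed into powers of $\Theta$.

**Gradient flows** (see [P, §§1–2]). A Lipschitz function $f$ on an open subset of a Riemannian manifold is *$\mu$-concave* if $f(\gamma(s))-\mu s^2/2$ is concave along unit speed geodesics $\gamma$. Such a function has a gradient satisfying $\langle\nabla f,w\rangle\ge df(w)$ for all $w$. It has a unique forward gradient flow, whose speed is at most the Lipschitz constant of $f$.

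In time $s$ this flow multiplies the length of a curve by at most $e^{\mu s}$, as long as the curve stays in the domain. The same holds for the distance between two points, as long as minimal geodesics between them stay in the domain.

A minimum of $\mu$-concave functions is $\mu$-concave. If $K\ge-\kappa^2$, the distance from a point is $(\kappa+1/d)$-concave where it is at least $d$.

**Frame Bundle Lemma.** *Put $\bar\kappa=\sqrt{\kappa^2+2\delta}$ and $R_0=10^{-4}/\bar\kappa$. There are a number $t=c\delta^{3/2}$ and a closed simply connected Riemannian manifold $P$ of dimension $n=m(m+1)/2$ with the following properties.*

*(a) $-\bar\kappa^2\le K_P\le C/t^2$ and $\operatorname{Ric}_P\ge\delta/4$.*

*(b) Each unit tangent vector extends to a unit vector field $Z$ on $P$ with $|\nabla Z|\le C/t$.*

*(c) $\operatorname{vol}P\le C\operatorname{vol}M$, and $P$ is covered by $C\lambda^m$ balls of radius $R_0$.*

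*(d) There is $c_0=c_0(m)>0$ such that closed $2$-forms on $P$ with integral periods and $|\omega|\le c_0$ represent at most $N(M)$ classes in $H^2(P;\mathbb R)$.*

**Proof.** Run the Ricci flow on $M$ for time $c\delta$. The reaction term in the evolution of the curvature tensor is bounded by $C$. By Hamilton's maximum principle and Shi's estimates ([Ha], [S]; compare [R]), we get a metric $g'$ that is $2$-bi-Lipschitz to the given one and satisfies
$$K\ge-\kappa^2-\delta,\qquad \operatorname{Ric}\ge\delta/2,\qquad |\mathrm{Rm}|\le C,\qquad|\nabla \mathrm{Rm}|\le C\delta^{-1/2}.$$

Let $P$ be the universal cover of the oriented orthonormal frame bundle of $g'$. It is a principal bundle $\pi\colon P\to M$ with group $G=SO(m)$ or $Spin(m)$. Let $\vartheta$ be the connection form and $\Omega$ its curvature. Fix a bi-invariant metric on $G$ and give $P$ the metric $\pi^*g'+t^2|\vartheta|^2$.

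(a) Let $X+U$ and $Y+V$ be orthonormal, with $X,Y$ horizontal and $U,V$ vertical. Put $u=\vartheta(U)$ and $v=\vartheta(V)$. By O'Neill's formulas ([B, Ch. 9]; compare [FY]), the curvature of their span is
$$\mathrm{Rm}_{g'}(X,Y,Y,X)+\tfrac{t^2}4|[u,v]|^2+O\big(t^2|[u,v]|\,|\Omega|\big)+O\big(t|\nabla\Omega|+t^2|\Omega|^2\big).$$
Completing the square shows that this is at least $-\kappa^2-\delta-Ct\delta^{-1/2}$. It is also at most $C/t^2$. Similarly, for a unit vector $X+U$,
$$\operatorname{Ric}_P(X+U,X+U)\ge\operatorname{Ric}_{g'}(X,X)+c|U|^2/t^2-Ct\delta^{-1/2},$$
because $G$ is semisimple. This gives (a) if the constant in $t$ is small.

(b) The standard horizontal fields and the normalized fundamental fields form a global orthonormal frame. By the structure equations, its brackets are bounded by $C/t$. Take for $Z$ a field with constant coefficients in this frame and use the Koszul formula.

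(c) The fibers have diameter at most $Ct\le R_0/2$ and volume at most $C$. By Myers' theorem, $\operatorname{diam}(M,g')\le C\delta^{-1/2}\le C\lambda R_0$. Now apply the Bishop–Gromov inequality on $(M,g')$.

(d) Since $H^1(G;\mathbb R)=H^2(G;\mathbb R)=0$, we have $[\omega]=\pi^*x$ for a unique $x\in H^2(M;\mathbb R)$. The image of $\pi_2(P)$ in $\pi_2(M)$ has index at most $2$, so $2x$ is integral.

After averaging over $G$ we may assume that
$$\omega=\pi^*\omega_1+d\langle\mu,\vartheta\rangle,$$
where $\omega_1$ represents $x$ and $\mu\colon P\to\mathfrak g$ is equivariant. On the fundamental fields of $\xi,\eta\in\mathfrak g$, the form $\omega$ equals $\pm\langle\mu,[\xi,\eta]\rangle$. Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, it follows that $|\mu|\le Ct^2c_0$.

On horizontal vectors $\omega=\pi^*\omega_1+\langle\mu,\Omega\rangle$, so $|\omega_1|\le Cc_0$. For small $c_0$, the class $2x$ is therefore counted by $N(M)$. ∎

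**Bochner Lemma.** *Every exact $2$-form $\omega$ on $P$ has a primitive $\zeta$ with $\|\zeta\|_\infty\le\Theta^C\|\omega\|_\infty$.*

**Proof.** Let $\Delta$ be the nonnegative Hodge Laplacian. Put $\omega_s=e^{-s\Delta}\omega$ and $\xi_s=d^*\omega_s$. Then $\omega_s\to0$ and $\partial_s\omega_s=-d\xi_s$, so $\zeta=\int_0^\infty\xi_s\,ds$ is a primitive. The Weitzenböck formulas give
$$(\partial_s+\Delta)|\omega_s|^2\le-2|\nabla\omega_s|^2+Ct^{-2}|\omega_s|^2,\qquad(\partial_s+\Delta)|\xi_s|^2\le-\tfrac\delta2|\xi_s|^2 .$$
Since $|\xi_s|\le C|\nabla\omega_s|$, the maximum principle applies to $|\omega_s|^2+cs|\xi_s|^2$. It yields $|\xi_s|\le Cs^{-1/2}\|\omega\|_\infty$ for $s\le t^2$. After that time $\|\xi_s\|_\infty$ decays at the rate $e^{-\delta s/4}$. Hence $|\zeta|\le C\big(t+1/(t\delta)\big)\|\omega\|_\infty$. ∎

**Short loops** (see [BK, §2]). Let $\rho_0=ct$, with $c$ so small that every $\exp_x$ on $P$ is a local diffeomorphism on the ball of radius $10\rho_0$ and distorts lengths there by a factor of at most $2$.

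A loop $\alpha$ at $x$ of length less than $\rho_0$ lifts to a path in $T_xP$ starting at $0$. Denote the endpoint of this path by $[\alpha]$. Then $|[\alpha]|$ is at most the length of $\alpha$. Moreover, $[\alpha]$ varies continuously in continuous families of such loops, and the base point may move.

Write $\gamma_v$ for the geodesic with initial vector $v$, parametrized on $[0,1]$. The loop $\alpha$ is homotopic to $\gamma_{[\alpha]}$ through loops at $x$ that are no longer than $\alpha$.

We need one fact from collapsing theory. By [CFG, Theorem 1.3], a complete metric with $|K|\le1$ is $2$-bi-Lipschitz to a metric with $|K|\le C$ that has the following property. Each point has a neighborhood $V$, containing a ball of radius $c$, which has a normal covering with injectivity radius at least $c$.

Two sufficiently short loops that are homotopic in $V$ lift to paths with common endpoints in a normal coordinate ball of this covering. So they are homotopic through short loops. After rescaling, and decreasing the constant in $\rho_0$, we obtain:

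$(*)$ *Every $p\in P$ has an open neighborhood $V\supset B(p,\rho_0)$ such that the geodesic loops at $p$ of length less than $\rho_0$ represent pairwise distinct elements of $\pi_1(V,p)$.*

**Rips complexes.** Let $X$ be a Riemannian $n$-manifold, $U\subset X$ and $s>0$. Let $C_q(U,s)$ be the free abelian group on the $(q+1)$-tuples of points of $U$ of diameter at most $s$. It carries the usual boundary operator $\partial$ and the $\ell^1$-norm. We write $\partial^*$ for the coboundary.

**Definition.** *Let $U\subset U'$ and $s\le s'$. The inclusion $(U,s)\to(U',s')$ is called $(\nu,a)$-finite if there is a homomorphism $h\colon C_*(U,s)\to C_{*+1}(U',s')$ of norm at most $a$ such that in each degree $q\le n$*
$$\mathrm{id}-\partial h-h\partial=\sum_{j\le\nu}\varphi_j(\cdot)\,y_j ,$$
*where $y_j\in C_q(U',s')$ and the homomorphisms $\varphi_j\colon C_q(U,s)\to\mathbb Z$ have norm at most $a$.*

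The property persists when the source is made smaller or the target larger.

## 2. Proofs

**Proof of Theorems A and B.**

We will show that
$$\operatorname{vol}M\ge\Theta^{-C\lambda^m}/N(M).\tag{1}$$
By Myers and Bishop–Gromov, $\operatorname{vol}B(x,c)\ge c\delta^{m/2}\operatorname{vol}M$ for all $x\in M$. By [CGT, §4], $\operatorname{inj}(x)\ge c\operatorname{vol}B(x,c)$. So (1) implies the same bound for $\operatorname{inj}M$.

Theorem A is the case $\kappa=0$, $\lambda=1$. In Theorem B we have $K\ge-m$, so we may take $\kappa=\sqrt m$. Then both $\lambda$ and $\log\Theta$ are at most $C\delta^{-1/2}$.

Fix $p\in P$. The proof of (1) rests on two statements, which are proved later in this section.

**Key Lemma.** *There are a number $\rho$ with $\Theta^{-C}\le\rho\le\rho_0/10$, a countable abelian group $\Gamma$, and a map $\theta$ from the loops in $P$ of length at most $10\rho$ to $\Gamma$, such that:*

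*(i) $\theta$ is constant along continuous families of such loops, where the base point may move;*

*(ii) $\theta(\alpha\beta)=\theta(\alpha)+\theta(\beta)$ whenever $\alpha$ and $\beta$ have the same base point and $\alpha\beta$ has length at most $10\rho$;*

*(iii) $\theta$ is injective on the set of geodesic loops at $p$ of length at most $\rho$.*

**Proposition.** *Let $X$ be a closed Riemannian $n$-manifold with $K\ge-10^{-8}$ that is covered by $J$ balls of radius $1$. Then for $0<s\le1/2$ the inclusion $(X,s/C)\to(X,s)$ is $(CJ,s^{-C})$-finite, where $C=C(n)$.*

*Step 1. A cocycle.* For $|xy|\le\rho$ choose a minimal geodesic $\overline{xy}$, in such a way that $\overline{yx}$ is its reverse. For a path $\alpha$ from $x$ to $y$ of length at most $3\rho$, and for a triple $(x,y,z)$ of diameter at most $\rho$, put
$$\hat\theta(\alpha)=\theta(\alpha\,\overline{yx}),\qquad\tau(x,y,z)=\theta(\overline{xy}\ \overline{yz}\ \overline{zx}).$$
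If $\beta$ runs from $y$ to $z$ and $\alpha\beta$ has length at most $3\rho$, then
$$\hat\theta(\alpha\beta)=\hat\theta(\alpha)+\hat\theta(\beta)+\tau(x,y,z).\tag{2}$$
Indeed, consider the product of the three loops
$$\alpha\,\overline{yx},\qquad \overline{xy}\,\beta\,\overline{zy}\ \overline{yx},\qquad \overline{xy}\ \overline{yz}\ \overline{zx}.$$
It has length at most $10\rho$, and removing backtracks turns it into $\alpha\beta\,\overline{zx}$. The middle loop shrinks freely to $\beta\,\overline{zy}$. So (2) follows from (i) and (ii).

Applying (2) to the two bracketings of $\overline{x_0x_1}\ \overline{x_1x_2}\ \overline{x_2x_3}$ shows that $\tau$ is a $\Gamma$-valued $2$-cocycle on $C_*(P,\rho)$.

*Step 2. The box principle.* Apply the Proposition to $P$, with $R_0$ as the unit of length. It shows that $(P,\rho_1)\to(P,\rho)$ is $(\nu,a)$-finite, where
$$\rho_1=\rho/C,\qquad\nu\le C\lambda^m,\qquad a\le\Theta^C .$$
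Let $h$, $\varphi_j$, $y_j$ be the corresponding data, with $\varphi_j$ and $y_j$ taken in degree $2$.

Choose $\varepsilon\ge\Theta^{-C}$, the reciprocal of an integer, such that $\nu a\varepsilon\le c\rho_1^2$ for a sufficiently small $c$. Let $\Gamma^*=\operatorname{Hom}(\Gamma,\mathbb T)$, with its Haar probability measure, and put
$$\mathcal B=\{\chi\in\Gamma^*:\ |\chi(\tau(y_j))|\le\varepsilon\ \text{ for all } j\}.$$
Divide $\mathbb T^\nu$ into cubes of side $\varepsilon$. One of them has preimage of measure at least $\varepsilon^\nu$ under $\chi\mapsto(\chi(\tau(y_j)))_j$. Differences of elements of that preimage lie in $\mathcal B$. Hence
$$\operatorname{meas}\mathcal B\ge\varepsilon^\nu\ge\Theta^{-C\lambda^m}.\tag{3}$$

Let $\chi\in\mathcal B$, and lift $\chi(\tau(y_j))$ to $z_j\in[-\varepsilon,\varepsilon]$. Put $w=\sum z_j\varphi_j$ and $b=\chi\circ\tau\circ h$. Since $\chi\circ\tau$ is a cocycle, on $C_2(P,\rho_1)$ we have
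$$\chi\circ\tau\equiv w+\partial^*b\pmod{\mathbb Z},\qquad |w|\le c\rho_1^2 .\tag{4}$$
Thus $\partial^*w$ takes integer values of size less than $1$, and $w$ is a real cocycle.

*Step 3. From $\chi$ to a $2$-form.* We now turn (4) into a differential character in the sense of [CS], by the Čech–de Rham construction.

By Bishop–Gromov there is a smooth partition of unity $\psi_i$ on $P$, supported in balls $B(q_i,\rho_1/10)$ of multiplicity at most $C$, with $|d\psi_i|\le C/\rho_1$. Define
$$\omega=\sum w(q_i,q_j,q_k)\,\psi_i\,d\psi_j\wedge d\psi_k .$$
For points $o,o'$ define, on $B(o,\rho_1/4)$ and on $B(o,\rho_1/4)\cap B(o',\rho_1/4)$ respectively,
$$\eta_o=\sum w(o,q_i,q_j)\,\psi_i\,d\psi_j,\qquad f_{oo'}=\sum w(o,o',q_i)\,\psi_i .$$
By (4), $|\omega|\le c_0$ and $|\eta_o|\le1$. From $\partial^*w=0$ and $\sum\psi_i=1$ we get
$$d\eta_o=\omega,\qquad\eta_{o'}-\eta_o=-df_{oo'},\qquad f_{o'o''}-f_{oo''}+f_{oo'}=w(o,o',o'').$$
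In particular $\omega$ is closed.

For a piecewise smooth path $\alpha\subset B(o,\rho_1/4)$ from $x$ to $y$, of length at most $\rho_1/10$, put
$$I(\alpha)=\int_\alpha\eta_o+f_{ox}(x)-f_{oy}(y)-w(o,x,y).$$
Replacing $o$ by $o'$ changes this by $-\partial^*w(o,o',x,y)=0$, so it does not depend on $o$. If $\beta$ runs from $y$ to $z$ and $\alpha\beta$ is still this short, then $\partial^*w(o,x,y,z)=0$ gives
$$I(\alpha\beta)=I(\alpha)+I(\beta)+w(x,y,z).$$
Together with (2) and (4), this shows that
$$H(\alpha)=I(\alpha)-\chi(\hat\theta(\alpha))-b(x,y)\in\mathbb T$$
is additive under concatenation. By subdivision, $H$ extends to an additive function on all piecewise smooth paths.

By (4), $w(x,x,x)+b(x,x)\equiv0$. So for a loop $\alpha$ at $x$ of length at most $\rho_1/10$ we have
$$H(\alpha)\equiv\int_\alpha\eta_x-\chi(\theta(\alpha)).$$
In particular $H$ changes sign when a path is reversed. If $\alpha$ bounds a sufficiently small smooth triangle, then $\theta(\alpha)=0$ by (i), and $H(\alpha)$ is the integral of $\omega$ over the triangle.

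Triangulating finely, we conclude that $H(\partial F)\equiv\int_F\omega$ for every smooth map $F$ of a compact oriented surface into $P$. This has two consequences. First, $\omega$ has integral periods. Second, if $\alpha$ is a loop at $p$ of length at most $\rho_1/10$ and $F$ is a disk spanning it, then
$$\chi(\theta(\alpha))\equiv\int_\alpha\eta_p-\int_F\omega\pmod{\mathbb Z}.\tag{5}$$
Such a disk exists because $P$ is simply connected.

*Step 4. Counting.* By part (d) of the Frame Bundle Lemma, the forms $\omega$ obtained from the characters $\chi\in\mathcal B$ represent at most $N(M)$ classes.

Suppose that $\chi$ and $\chi'$ give the same class. By the Bochner Lemma, $\omega-\omega'=d\zeta$ with $|\zeta|\le\Theta^C$. Then (5) gives
$$|(\chi-\chi')(\theta(\alpha))|\le\Big|\int_\alpha(\eta_p-\eta_p'-\zeta)\Big|\le\Theta^C\operatorname{length}\alpha .$$
Choose $\ell\in[\Theta^{-C},\rho_1/10]$ such that the right side is at most $1/6$ for loops of length at most $\ell$. Let $S$ be the finite set of geodesic loops at $p$ of length at most $\ell$. We have shown that $\mathcal B$ is covered by $N(M)$ translates of
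$$\mathcal B_S=\{\chi:\ |\chi(\theta(\alpha))|\le1/6\ \text{ for all }\alpha\in S\}.$$

By (iii) and the orthogonality of characters,
$$\int_{\Gamma^*}\Big|\sum_{\alpha\in S}e^{2\pi i\chi(\theta(\alpha))}\Big|^2d\chi=\#S .$$
On $\mathcal B_S$ the sum has real part at least $\#S/2$. So $\operatorname{meas}\mathcal B_S\le4/\#S$, and (3) yields
$$\#S\le4\,\Theta^{C\lambda^m}N(M).$$

Finally, $\exp_p$ is at most $\#S$-to-one on the ball of radius $\ell/2$. Indeed, if $v_0,v_1,\dots$ are the preimages of a point, then the vectors $[\gamma_{v_i}\gamma_{v_0}^{-1}]$ are distinct, by uniqueness of lifts. Hence $\operatorname{vol}P\ge c\ell^n/\#S$. Part (c) of the Frame Bundle Lemma now gives (1). ∎

**Proof of Corollary 2.**

Put $r=\min\{\operatorname{inj}M,1\}/10$. Apply the Proposition to $M$, with the Myers diameter bound as the unit of length. By Theorem A, the inclusion $(M,r/C)\to(M,r)$ is $(\nu,a)$-finite with $\nu\le C$ and $a\le(N(M)/\delta)^C$.

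Since $r$ is less than the convexity radius, filling tuples by geodesic simplices defines a chain map from $C_*(M,r)$ to singular chains. Taking the vertices of sufficiently small singular simplices defines a chain map into $C_*(M,r/C)$. The composition induces the identity on $H_*(M;\mathbb Z)$.

Fix $q\le m$. Each character of $H_q(M;\mathbb Z)$ thus gives a $\mathbb T$-valued cocycle $z$ on $C_q(M,r)$, and we may choose one such cocycle for each character. Let $L$ be the least integer greater than $(m+2)\nu a$.

Suppose that a cocycle $z$ satisfies $|z(y_j)|\le1/L$ for all $j$. As in Step 2, its restriction is then cohomologous to the reduction of a real cocycle, so the corresponding character vanishes on torsion. Hence among any $L^\nu+1$ characters of $H_q(M;\mathbb Z)$, two agree on the torsion subgroup. Every character of that subgroup extends to $H_q(M;\mathbb Z)$, so its order is at most $L^\nu$. ∎

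**Proof of the Key Lemma.**

Let $\mathrm{pr}\colon TP\to P$ be the projection, and put
$$E=\{v\in TP:\ |v|<\rho_0,\ \exp v=\mathrm{pr}(v)\}.$$
The map $(\mathrm{pr},\exp)$ is a local diffeomorphism on vectors of length less than $\rho_0$. So $E$ is a manifold and $\mathrm{pr}\colon E\to P$ is a local diffeomorphism. Give $E$ the pulled-back metric. The sets $\{v\in E:|v|\le r\}$ with $r<\rho_0$ are compact. A continuous family of loops $\alpha_s$ of length less than $\rho_0$ defines a path $[\alpha_s]$ in $E$.

We record two properties of $E$.

First, let $Z$ be a field as in part (b) of the Frame Bundle Lemma. Its flow for time $s$ multiplies the length of $\gamma_v$ by at most $e^{C|s|/t}$. So along a path of length $s$ in $E$, the function $|v|$ changes by a factor of at most $e^{Cs/t}$. By decreasing the constant in $\rho_0$, we may assume that this factor is at most $2$ for $s\le\rho_0$.

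Second, moving the base point of $\gamma_v$ once around $\gamma_v$ gives a closed family of loops. So $\gamma_v$ lifts to a *closed* loop in $E$ at $v$.

Put
$$D=2\pi\sqrt{(n-1)/\delta},\qquad\rho=\frac{\rho_0^3\,e^{-\bar\kappa D}}{400D^2}.$$
Since $\bar\kappa D\le C\lambda$, we have $\rho\ge\Theta^{-C}$.

**Sublemma 1.** *Every $v\in E$ with $|v|\le10\rho$ lies on a unique continuous section $\sigma\colon P\to E$, and $|\sigma|<\rho_0/10$ everywhere.*

**Proof of Sublemma 1.** Suppose that the component of $v$ contains a point $u$ with $|u|=\rho_0/10$. Choose such a point closest to $v$, at distance $R$.

By the first property, $R>\rho_0$, and the ball $B(v,R+\rho_0)$ lies in the compact set $\{|\cdot|\le\rho_0/5\}$. So the points of this ball are joined to $v$ by minimal geodesics. In particular, the Hessian comparison for $\operatorname{dist}_v$ holds in its interior.

Let $\gamma\colon[0,R]\to E$ be a unit speed minimal geodesic from $v$ to $u$. Since $\operatorname{Ric}_E\ge\delta/4$, Myers' argument gives $R\le D$.

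We have $|\gamma(\rho_0)|\le20\rho$. By the second property, the geodesic loop corresponding to $\gamma(\rho_0)$ lifts to a closed loop $\beta_{\rho_0}$ in $E$. Move this loop by the gradient flow of $\operatorname{dist}_v$. Since $\gamma$ is a gradient curve, we obtain loops $\beta_s$ based at $\gamma(s)$.

As long as $s\le R$ and $\beta_s$ is shorter than $\rho_0/10$, it lies in the region $s/2\le\operatorname{dist}_v\le R+\rho_0/2$. There $\operatorname{dist}_v$ is $(\bar\kappa+2/s)$-concave. Therefore
$$\operatorname{length}\beta_s\le20\rho\,e^{\bar\kappa D}(D/\rho_0)^2=\rho_0/20 .$$
So the flow continues up to $s=R$, and this bound persists.

The path $[\mathrm{pr}\circ\beta_s]$ is a lift of $\mathrm{pr}\circ\gamma$ that starts at $\gamma(\rho_0)$. Hence it equals $\gamma(s)$. At $s=R$ this gives $|u|\le\rho_0/20$, a contradiction.

Thus $|\cdot|<\rho_0/10$ on the component of $v$, and this component is compact. It is therefore a covering space of $P$. Since $P$ is simply connected, it is a section. ∎

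For a loop $\alpha$ of length at most $10\rho$, let $\sigma_\alpha$ be the section through $[\alpha]$. Let $V$ be as in $(*)$. Define $\theta(\alpha)\in\pi_1(V,p)$ to be the class of the geodesic loop with initial vector $\sigma_\alpha(p)$. Let $\Gamma$ be the subgroup generated by these classes.

Property (i) holds because a path in $E$ stays in one component. Property (iii) follows from $(*)$.

For (ii), note that $x\mapsto[\gamma_{\sigma_\alpha(x)}\gamma_{\sigma_\beta(x)}]$ is a continuous section through $[\alpha\beta]$. So it equals $\sigma_{\alpha\beta}$, and we evaluate at $p$.

It remains to see that $\Gamma$ is abelian. Let $\alpha'$ and $\beta'$ be the geodesic loops at $p$ given by $\sigma_\alpha(p)$ and $\sigma_\beta(p)$. Let $\beta'_s$ be the restriction of $\beta'$ to $[0,s]$. The path $[(\beta'_s)^{-1}\alpha'\beta'_s]$ starts on the section $\sigma_\alpha$, so it stays there. At $s=1$ it lies over $p$. Hence $[(\beta')^{-1}\alpha'\beta']=[\alpha']$, and $\theta(\alpha)$ and $\theta(\beta)$ commute. ∎

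**Proof of the Proposition.**

We begin with a form of Gromov's covering lemma that keeps track of norms.

**Sublemma 2.** *Let $U\subset X$, and let $o_1,\dots,o_J$ be a maximal $u$-separated subset of $U$. Put $r_l=2\cdot12^l u$ and assume that $r_n\le1$. Suppose that the inclusions*
$$(B(o_i,r_l),s/C_1)\to(B(o_i,10r_l),s)$$
*are $(C_1,s^{-C_1})$-finite for all $i$, all $l\le n$ and all $s\le1/2$. Then for all $s\le1/2$ the inclusion*
$$\big(U,\min\{u,s/C_2\}\big)\to\Big(\bigcup_iB(o_i,r_{n+1}),\,s\Big)$$
*is $(C_2J,s^{-C_2})$-finite, where $C_2=C_2(n,C_1)$.*

**Proof of Sublemma 2.** Here constants may depend on $C_1$. Put $s_l=sC_1^{\,l-n-1}$. For a tuple $I=(i_0,\dots,i_p)$ of indices, put $U_I^l=\bigcap_{i\in I}B(o_i,r_l)$. Consider the Mayer–Vietoris complexes
$$T^l=\bigoplus_I\ I\otimes C_*(U^l_I,s_l),\qquad d=\check\partial+(-1)^p\partial ,$$
where $\check\partial$ is the simplicial boundary in $I$. Let $\iota\colon T^l\to T^{l+1}$ be the inclusions. By Bishop–Gromov, at most $CJ$ of the sets $U_I^l$ with $p\le n$ are nonempty.

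If $U_I^l$ is nonempty, then
$$U_I^l\subset B(o_{i_0},r_l)\subset B(o_{i_0},10r_l)\subset U_I^{l+1}.$$
So $(U_I^l,s_l)\to(U_I^{l+1},s_{l+1})$ is $(C,s^{-C})$-finite, with some homotopy $h_I$.

Put $h^l=\bigoplus(-1)^ph_I$ and $G^l=\iota-dh^l-h^ld$. This is a chain map $T^l\to T^{l+1}$, and $G^l=F^l+L^l$, where
$$F^l=\bigoplus_I(\mathrm{id}-\partial h_I-h_I\partial),\qquad L^l=-(\check\partial h^l+h^l\check\partial).$$
In each total degree at most $n$, the map $F^l$ is a sum of at most $CJ$ terms $\varphi(\cdot)y$ with $\|\varphi\|\le s^{-C}$. In these degrees $h^l$, $G^l$ and $L^l$ have norm at most $s^{-C}$.

Each $L^l$ lowers $p$ by one, so $L^n\cdots L^0=0$ in total degrees at most $n$. In these degrees we therefore have
$$G^n\cdots G^0=\sum_{l=0}^nG^n\cdots G^{l+1}\,F^l\,L^{l-1}\cdots L^0 .$$
The right side is again a sum of at most $CJ$ terms $\varphi(\cdot)y$ with $\|\varphi\|\le s^{-C}$. The left side is chain homotopic to the inclusion, by the homotopy $\sum_l\iota\, h^lG^{l-1}\cdots G^0$. In these degrees this homotopy has norm at most $s^{-C}$.

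For $x\in U$ choose $i(x)$ with $|x\,o_{i(x)}|\le u$. The Alexander–Whitney formula
$$(x_0,\dots,x_q)\mapsto\sum_{p=0}^q\big(i(x_0),\dots,i(x_p)\big)\otimes(x_p,\dots,x_q)$$
defines a chain map $C_*(U,\min\{u,s_0\})\to T^0$, of norm at most $n+1$ in degrees at most $n$.

There is also a chain map $T^{n+1}\to C_*(\bigcup_i B(o_i,r_{n+1}),s)$ of norm at most $1$. It forgets $I$ if $p=0$ and vanishes otherwise. Composing the inclusion $T^0\to T^{n+1}$ with these two maps gives the inclusion in the statement, and the claim follows. ∎

Let $k(x,r)$ be the largest number of minimal geodesics of length $r$ that start at $x$ and make pairwise angles of at least $\pi/4$. It is non-increasing in $r$, and it is bounded by some $k_0(n)$. We prove the following statement by downward induction on $k$.

$(\mathrm I_k)$ *There is $C_k=C_k(n)$ with the following property. Let $r\le1$ and $s\le1/2$, and suppose that $k(x',1000r)\ge k$ for all $x'\in B(x,10r)$. Then $(B(x,r),s/C_k)\to(B(x,10r),s)$ is $(C_k,s^{-C_k})$-finite.*

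For $k>k_0$ there is nothing to prove. Assume $(\mathrm I_{k+1})$, and let $B(x,r)$ be as in $(\mathrm I_k)$. Put $R=1000r$, $x_0=x$ and $t_j=2^{-j}r$.

Suppose that $x_j$ has been chosen, that $t_j>s/2$, and that some $x'\in B(x_j,2t_j)$ satisfies $k(x',t_j/2)\le k$. In that case put $x_{j+1}=x'$. Otherwise stop. All the centers lie in $B(x,4r)$.

We claim that $B(x',3t_j)$, which contains $B(x_j,t_j)$, can be deformed within itself into $B(x',t_j/2)=B(x_{j+1},t_{j+1})$. The deformation takes time at most $5t_j$ and has speed at most $1$. It multiplies distances by at most $e^{10t_j/R}$.

By monotonicity, $k(x',t_j/2)=k(x',R)=k$. If $k=0$, then $X\subset B(x',t_j/2)$ and the claim is trivial. Otherwise choose $k$ minimal geodesics of length $R$ from $x'$ as in the definition of $k(x',R)$. Let $z_1,\dots,z_k$ be their endpoints, and put
$$f(y)=\min_i|z_iy| .$$
The functions $|z_i\cdot|$, and hence $f$, are $(2/R)$-concave on $B(x',10r)$.

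Suppose that $e=|x'y|$ lies in $[t_j/2,3t_j]$. A minimal geodesic from $x'$ to $y$ makes an angle less than $\pi/4$ with one of the chosen geodesics, since otherwise $k(x',t_j/2)>k$. By first variation and concavity,
$$f(y)\le R-e\cos\tfrac\pi4+e^2/R\le f(x')-0.69\,e .$$
Let $w$ be the initial direction of any minimal geodesic from $y$ to $x'$. Using concavity again,
$$\langle\nabla f,w\rangle\ge d_yf(w)\ge0.69-e/R>\tfrac12 .$$
So in this annulus the gradient flow of $f$ decreases the distance to $x'$ at a rate of at least $1/2$. Minimal geodesics between points of $B(x',3t_j)$ stay in $B(x',10r)$, so the distance estimate for gradient flows applies. This proves the claim.

Let $j$ be the index at which the process stops. Concatenating the deformations gives a homotopy in $B(x,7r)$ from the inclusion of $B(x,r)$ to a map
$$\Psi\colon B(x,r)\to B(x_j,t_j).$$
It takes time at most $10r$, has speed at most $1$, and consists of $2$-Lipschitz maps.

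Sample this homotopy at time steps $s'=s/C$ and add up the prism operators. This gives a chain homotopy between the inclusion and $\Psi_\#$, regarded as maps $C_*(B(x,r),s')\to C_*(B(x,10r),s)$. Its norm in degrees at most $n$ is at most $C/s$. So it suffices to show that
$$(B(x_j,t_j),s/C)\to(B(x_j,2t_j),s)$$
is $(C,s^{-C})$-finite.

If $t_j\le s/2$, coning from $x_j$ shows that this inclusion is $(1,1)$-finite.

If $t_j>s/2$, then $k(x',t_j/2)\ge k+1$ for all $x'\in B(x_j,2t_j)$. So $(\mathrm I_{k+1})$ applies to every ball of radius at most $t_j/2000$ centered in $B(x_j,t_j)$. Apply Sublemma 2 with
$$U=B(x_j,t_j),\qquad u=\frac{t_j}{4000\cdot12^n}.$$
The number of centers is at most $C$, we have $u\ge s/C$, and the enlarged balls lie in $B(x_j,2t_j)$. This proves $(\mathrm I_k)$.

The hypothesis of $(\mathrm I_0)$ holds for every ball of radius at most $1$. Apply Sublemma 2 once more, with $U=X$ and $u=1/(2\cdot12^n)$. By Bishop–Gromov there are at most $CJ$ centers, and the Proposition follows. ∎

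## 3. Remarks and Open Questions

**Remark.** The dependence on $N(M)$ in Theorem A is optimal. Let $W_k=SU(3)/S_k$, where
$$S_k=\{\operatorname{diag}(z^k,z^{k+1},z^{-2k-1})\}.$$
Give these spaces the metrics induced by one fixed Aloff–Wallach metric on $SU(3)$. After a fixed rescaling, they are uniformly pinched for large $k$ ([Hu]).

The maximal torus $T^2$ is totally geodesic, and it projects to a closed geodesic of length at most $C/k$. So $\operatorname{inj}W_k\le C/k$. Likewise $\operatorname{vol}W_k\le C/k$, since $S_k$ has length at least $ck$.

Choose disks $D_1,D_2\subset SU(3)$ bounded by the circles $\operatorname{diag}(z,1,\bar z)$ and $\operatorname{diag}(1,z,\bar z)$. Adding a $2$-chain in $T^2$ to $kD_1+(k+1)D_2$ gives a chain with boundary $S_k$. It projects to a generator of $H_2(W_k;\mathbb Z)=\mathbb Z$. The added chain has one-dimensional image, so this generator has area at most $Ck$, and $N(W_k)\le Ck$.

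Thus $N\cdot\operatorname{inj}$ and $N\cdot\operatorname{vol}$ stay between two positive constants along this sequence.

**Remark.** Fix $m$ and $\delta$, and let $M_i$ be closed simply connected $\delta$-pinched $m$-manifolds. Then $\operatorname{inj}M_i\to0$ if and only if $N(M_i)\to\infty$. One implication is Theorem A. The other follows from Cheeger–Gromov compactness, since $N$ stays bounded along a smoothly or $C^{1,\alpha}$-convergent sequence. In particular, in the examples of [ACH] and [GJQT], the least area of a generator of $H_2(S^2\times S^3;\mathbb Z)$ must tend to infinity.

On an odd-dimensional sphere, the $\delta$-pinched Berger metrics have injectivity radius at most a constant times $\sqrt\delta$. So the exponent in Theorem A is at least $1/2$. The exponent given by our proof is very large.

**Question 1.** Does every closed simply connected $\delta$-pinched $m$-manifold with finite $\pi_2$ satisfy $\operatorname{inj}M\ge c(m)\sqrt\delta$?

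By (1), the bound remains polynomial as long as $K\ge-\Lambda\delta$ for a fixed $\Lambda$, with an exponent depending on $m$ and $\Lambda$. We do not know whether the exponential loss in Theorem B really occurs.

**Question 2.** Are there, in some fixed dimension, closed $2$-connected manifolds with $K\le1$ and $\operatorname{Ric}\ge\delta$ whose injectivity radii tend to zero faster than every power of $\delta$?
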